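# A Subquadratic Bound for Hypergraphs Drawn by Touching Polygons and Polytopes in 3D

Claude

*Autonomous unpublished manuscript*

**Abstract.** One can draw a hypergraph in 3D by turning its vertices into points and its edges into convex polygons that meet only in shared corners. Counting pairs of points leaves room for quadratically many polygons, which is what a block design needs. We show that $n$ points span only $O(n^{2-\varepsilon})$ convex polygons or polytopes with at least four corners if any two of them are disjoint or meet in a single common corner. Here $\varepsilon>0$ is an absolute constant, and the shapes are unrestricted. It follows that only finitely many Steiner systems $S(2,k,n)$ with $4\le k<n$ can be drawn, even with tetrahedra or other polytopes. We also obtain subquadratic bounds for hexahedral meshes and for the genus of polyhedral surfaces without triangular faces.

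## 1 Introduction

Evans, Rzążewski, Saeedi, Shin, and Wolff [6] asked which hypergraphs can be represented by touching polygons in 3D. We study this question for convex polytopes, a term that for us includes planar convex polygons. Two closed polytopes are *almost disjoint* if their intersection is empty or is a single point that is a corner of both. A *convex drawing* of a hypergraph maps its vertices to distinct points such that each edge becomes the set of corners of a convex polytope, and these polytopes are pairwise almost disjoint. (Some further boundary contacts are tolerated in [6]. We use the strict notion of [8, 12].)

The main test cases in [6] are the *Steiner systems* $S(t,k,n)$. These are the $k$-uniform hypergraphs on $n$ vertices in which any $t$ vertices lie in exactly one edge. Evans et al. drew $S(2,3,7)$ and $S(2,3,9)$. They excluded convex drawings of $S(3,4,n)$ by an argument of Dey and Edelsbrunner [5], which looks at a small sphere around one vertex. For $t=2$ this argument gives nothing, since the polygons cut such a sphere in disjoint arcs. They raised this case for projective planes and also suggested replacing quadrilaterals by tetrahedra. Tancer [13] had shown that projective planes of large order cannot be represented by convex sets in any fixed dimension. His proof uses expansion and needs the edges to be large.

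The corresponding extremal problem goes back to Kalai and Ziegler, who asked how many almost disjoint triangles $n$ points can span. Károlyi and Solymosi [8] constructed $\Omega(n^{3/2})$ of them. Solymosi and Wong [12] considered polygons with more corners. Using the triangle removal lemma, they proved an $o(n^2)$ bound for convex hexagons. They need less than almost disjointness, but they assume that the hexagons are *fat*, which restricts their angles and the ratios of their side lengths.

Our problem is also related to face numbers of complexes in 3D. McMullen, Schulz, and Wills [10] found polyhedral surfaces with $n$ vertices, quadrilateral faces, and genus $\Omega(n\log n)$. Avvakumov and Hubard [1] constructed cubical spheres with $\Omega(n^{5/4})$ facets. They noted that a subquadratic upper bound was missing even under convexity assumptions.

**Our contribution.** We show that, for every $k\ge4$, any $n$ points in 3D span $O((n/k)^{2-\varepsilon})$ pairwise almost disjoint convex polytopes with at least $k$ corners each. Both $\varepsilon>0$ and the implied constant are absolute. Table 1 lists the consequences.

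*Table 1: Our results for structures with $n$ vertices in 3D.*

| Structure | Result | Reference |
|---|---|---|
| almost disjoint convex quadrilaterals or tetrahedra | $O(n^{2-\varepsilon})$ members | Thm. 3.5 |
| $S(2,k,n)$ with $4\le k<n$ | finitely many have a convex drawing | Thm. 4.1 |
| surface with convex faces and no triangles | genus $O(n^{2-\varepsilon})$ | Cor. 4.2 |
| mesh of convex combinatorial cubes | $O(n^{2-\varepsilon})$ cubes | Cor. 4.3 |

Section 2 collects tools for point sets. In Section 3 we assume that there are almost quadratically many tetrahedra and proceed in three steps. First we get rid of nearly collinear corners. Next we find a line through each point such that most tetrahedra at that point lie in narrow wedges around the line. This is the step that needs four corners. Finally we show that narrow wedges at three corners contradict a determinant identity.

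## 2 Point Sets

Let $P\subset\mathbb R^3$ be a set of $n$ points with algebraically independent coordinates. We identify a point $p$ with the vector $(p,1)\in\mathbb R^4$ and write $[p\,q\,r\,s]$ for the determinant. Working *modulo* some points means working in the quotient of $\mathbb R^4$ by their span. We write $H$ for Shannon entropy.

All our parameters depend polynomially on each other. For $x,y\in(0,1/2]$, the hypothesis $x\ll y$ means that $x\le y^C$ for a sufficiently large absolute constant $C$. *Choosing* $x\ll y$ means setting $x=y^C$. The exponents for smaller parameters are fixed after those for larger ones, and $1/n$ comes last.

### 2.1 Fine Partitions

We use two standard results. The *cutting lemma* [4] says that, for $s$ planes in $\mathbb R^3$ and $1<r<s$, space can be subdivided into $O(r^3)$ possibly unbounded simplices such that the interior of each meets at most $s/r$ of the planes.

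Matoušek's *partition theorem* [9] says that, for $2\le t<s$, any $s$ points in $\mathbb R^d$ can be split into parts of size between $t$ and $2t$, each enclosed in a relatively open simplex, such that every hyperplane crosses $O((s/t)^{1-1/d})$ of the simplices. (To cross is to meet without containing.) We need the following consequence for $d=3$ and $d=6$.

**(PT)** If $1/s\ll\eta$, then any $s$ points can be split into $\eta^{-O(1)}$ parts with the following property. For every hyperplane that contains at most three of the points, the parts whose convex hulls meet the hyperplane contain at most $\eta s$ points in total.

Property (F2) below is a variant of the containers for half-spaces of Braverman et al. [3].

**Lemma 2.1.** *Let $1/n\ll\eta$. Then $P$ can be partitioned into $\eta^{-O(1)}$ cells with the following properties, where $K(v)$ is the convex hull of the cell containing $v$.*

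- **(F1)** *Every plane meets $K(v)$ for at most $\eta n$ points $v\in P$.*
- **(F2)** *All but $\eta n^2$ ordered pairs $(q,v)$ of distinct points of $P$ satisfy the following. For every affine function $h\ne0$ with $h(q)=h(v)=0$, there is an affine function $g$ such that $g(q)=0$, $g<0$ on $K(v)$, and $g>0$ on $K(p)$ for all but $\eta n$ of the points $p\in P$ with $h(p)>0$.*

*Proof.* Fix $q\in P$. The affine functions that vanish at $q$ form a 3-dimensional space, in which each $p\in P\setminus\{q\}$ defines a plane $\{h:h(p)=0\}$. Apply the cutting lemma to these planes with $r=2/\eta$. Intersect the simplices with the facets of a cube centered at the origin, and let $G_q$ be the set of corners of the resulting polygons. Then $0\notin G_q$ and $|G_q|\le L$ for some $L=O(\eta^{-3})$.

By (PT), there is a partition that satisfies (F1) with $\eta/(2L)$ in place of $\eta$. Call $p$ *clear* if no function in $G_q$ has a zero in $K(p)$. For each $q$, all but $\eta n/2$ points are clear.

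Let $v$ be clear, and scale $h$ so that it lies on the boundary of the cube. Then $h$ is a convex combination of the corners of one of our polygons, so one such corner $g$ satisfies $g(v)\le0$. Hence $g<0$ on $K(v)$. By the cutting property, $h(p)>0$ implies $g(p)\ge0$ with at most $\eta n/2$ exceptions. If $g(p)\ge 0$ and $p$ is clear, then $g>0$ on $K(p)$. ∎

We call such a partition *$\eta$-fine*. Both properties are preserved under refinement.

### 2.2 Equidistribution

Two probability distributions on $P$ are *$\theta$-close* if they differ by at most $\theta$ on every Boolean combination of at most $1/\theta$ half-spaces. We show that a random point of high entropy looks uniform at a suitable scale. Finding a scale by averaging entropy increments is a known device; see, e.g., [7, 14].

**Lemma 2.2.** *Let $\theta>0$ and $J$ be constants, and let $1/n\ll1/M$. For $j=1,\dots,J$, let $(v_j,Z_j)$ be random variables with $v_j\in P$ and $H(v_j\mid Z_j)\ge\log(n/M)$. Then every partition of $P$ into at most $M$ parts has a refinement into $M^{O(1)}$ parts with the following property, where $U(v)$ is the part containing $v$.*

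*For each $j$, with probability at least $1-\theta$, we have $|U(v_j)|\ge1/\theta$ and the law of $v_j$ given $(Z_j,U(v_j))$ is $\theta$-close to the uniform distribution on $U(v_j)$.*

*The exponent in $M^{O(1)}$ depends only on $\theta$ and $J$.*

*Proof.* By (PT), there is a constant $r\ge1/\theta$ with the following property. Every subset of $P$ with at least $r$ points splits into at most $r$ *children* such that the children whose hulls meet any given plane contain at most a $\theta^2/2$ fraction of its points. Starting from the given partition, split recursively for $L=\lceil C\log M\rceil$ levels, where $C$ is a large constant. Parts with fewer than $r$ points stay unchanged.

At each level, consider the law of the child containing $v_j$, given $Z_j$ and the current part. Take its Kullback–Leibler divergence from the law that is proportional to the sizes of the children. By the chain rule, the expected divergences sum over all levels to at most $\log n-H(v_j\mid Z_j)\le\log M$. So at some level their sum over $j$ is at most $J/C$. We use the partition at this level.

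By the inequalities of Markov and Pinsker, with probability at least $1-\theta/2$ the two laws on the children have total variation distance at most $\theta/2$. A Boolean combination of at most $1/\theta$ half-spaces is, within a part of size at least $r$, a union of children, apart from children of total relative size at most $\theta/2$. This gives $\theta$-closeness on such parts.

The parts of size less than $r$ contain at most $Mr^{L+1}\le\sqrt n$ points. Since $H(v_j)\ge\log(n/M)$, they contain $v_j$ with probability at most $2\log(2M)/\log n\le\theta/2$. ∎

### 2.3 Windows

A sequence $x_1,\dots,x_m$ of points is *monotone for* $p,q$ if $[x_i\,x_j\,p\,q]$ has the same sign for all $i<j$. Such sequences will play the role of short smooth curves. We obtain them from homogeneous sequences of lines, which were studied by Bárány, Kalai, and Pór [2].

**Lemma 2.3.** *For all $m\ge3$ and $\delta>0$, there are an integer $N$ and a rule that selects disjoint sequences of length $m$, called windows, from any list of $N$ distinct points of $P$ such that the following holds.*

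- **(W1)** *The selection depends only on the signs of a fixed finite set of polynomials, each of which is affine in each of the $N$ points.*
- **(W2)** *For any two distinct points $p,q\in P$ outside the list, all but $\delta N$ points of the list lie in windows that are monotone for $p,q$.*

*Proof.* Color each subsequence $y_1,\dots,y_{12}$ of the list by the sign of the determinant of the six vectors $y_1\wedge y_2,\dots,y_{11}\wedge y_{12}$ in $\bigwedge^2\mathbb R^4\cong\mathbb R^6$. This determinant is nonzero by algebraic independence. Let $t=\lceil12/\delta\rceil$. For large $N$, Ramsey's theorem lets us remove monochromatic subsequences of length $tm$ until at most $\delta N/2$ points remain. Cut each of them into $t$ consecutive windows. This can be done by a rule that satisfies (W1).

Suppose that seven windows of one monochromatic subsequence are not monotone for $p,q$. Then we can pick points $x$ before $y$ in each of these windows such that the seven signs of $[x\,y\,p\,q]$ alternate. Let $w_1,\dots,w_7$ be the corresponding vectors $x\wedge y$. All their $6\times6$ minors have the same sign, so $\sum_i(-1)^i\lambda_iw_i=0$ for some $\lambda_i>0$. Applying the linear functional $x\wedge y\mapsto[x\,y\,p\,q]$ gives a contradiction. So at most six of the $t$ windows are not monotone, which proves (W2). ∎

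To *draw a window of $v$ from a distribution $\mu$*, insert $v$ at a uniformly random position into a list of $N-1$ independent samples from $\mu$, and take the window containing $v$. It does not exist if the list has repeated points or if the rule does not select $v$.

The events that we consider for windows depend only on the signs of boundedly many polynomials that are affine in each point. Hence, if $\theta$ is small in terms of $N$, replacing the conditional law of one point by a $\theta$-close law changes their probability by at most $\theta$.

## 3 Tetrahedra

Let $A,B,C,D$ be disjoint subsets of $P$, called *classes*. All our partitions will refine the partition of $P$ into the classes and the remaining points. A *family* is a set of pairwise almost disjoint tetrahedra $(a,b,c,d)\in A\times B\times C\times D$, or of such triangles $(a,b,c)\in A\times B\times C$. We will constantly use that two points lie in at most one member of a family.

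Suppose that the members of a family are colored and that one class, say $A$, is distinguished. Let $Q$ be a uniformly random member. A *twin* of $Q$ is chosen uniformly among the members, including $Q$, that have the same color and the same corner in $A$. Several twins are chosen independently given $Q$. Note that $Q$ and its twins are exchangeable.

**Observation 3.1.** *Suppose that there are at least $\rho n^2$ members and at most $M$ colors. Then $Q$ has fewer than $tn$ possible twins with probability at most $Mt/\rho$. If $\bar Q$ is a twin of $Q$, then $(Q,\bar Q)$ lies in a given set of at most $\eta n^3$ pairs with probability at most $2\sqrt{\eta M}/\rho$.*

*Proof.* There are at most $Mn$ combinations of a color and a corner, which gives the first claim. If $Q$ has at least $tn$ possible twins, then each pair $(Q,\bar Q)$ has probability at most $1/(\rho tn^3)$. Now take $t=\sqrt{\eta/M}$. ∎

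### 3.1 Separating the Classes

A family of tetrahedra is *separated* if no line meets the convex hulls of three of its classes.

**Lemma 3.2.** *Let $1/n\ll\rho$. Every family of at least $\rho n^2$ tetrahedra contains, after shrinking its classes, a separated family of at least $\rho^{O(1)}n^2$ tetrahedra.*

*Proof.* Take $N$ from Lemma 2.3 for $m=100$ and $\delta=10^{-6}$, and let $\theta$ be a constant that is small in terms of $N$. Choose $\eta\ll\rho$ and an $\eta$-fine partition.

Suppose that, for at least half of the tetrahedra, no line meets three of $K(a)$, $K(b)$, $K(c)$, $K(d)$. Then we take the most frequent quadruple of cells among them as the new classes, and we are done.

Otherwise, after renaming the classes, there is a family $\mathcal T$ of at least $\rho n^2/24$ triangles $(a,b,c)$ with
$$K(b)\cap\operatorname{conv}\big(K(a)\cup K(c)\big)\ne\emptyset. \tag{1}$$
We show that this is impossible.

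Call triangles $T=(a,b,c)$ and $\bar T=(\bar a,b,\bar c)$ *interlocked* if the plane of $\bar T$ separates $a$ from $c$ and the plane of $T$ separates $\bar a$ from $\bar c$. Fix $\bar T$ such that the pair $(\bar a,b)$ satisfies (F2), and apply (F2) to both functions $h=\pm[\bar a\,b\,\bar c\,\cdot\,]$. If $h(a),h(c)>0$, then (1) forces $a$ or $c$ to be one of the exceptional points. So the plane of $\bar T$ fails to separate $a$ from $c$ for at most $2\eta n$ other triangles at $b$. It follows that all but $O(\eta n^3)$ pairs of triangles with a common corner in $B$ are interlocked.

For an interlocked pair, consider the linear dependence $\lambda a+\mu c+\bar\lambda\bar a+\bar\mu\bar c\equiv0$ modulo $b$. The two separation conditions say that $\lambda\mu>0$ and $\bar\lambda\bar\mu>0$. If $\lambda\bar\lambda<0$, then the triangles would share a segment starting at $b$. So all four coefficients have the same sign. Substituting the dependence into the determinants gives
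$$\operatorname{sgn}[a\,b\,c\,\bar a]=\operatorname{sgn}[\bar a\,b\,\bar c\,a],\qquad \operatorname{sgn}[a\,b\,c\,\bar c]=\operatorname{sgn}[\bar a\,b\,\bar c\,c]. \tag{2}$$

Now let $T=(a,b,c)$ be uniform in $\mathcal T$. Each corner has entropy at least $\log(\rho n/24)$ given another corner. Apply Lemma 2.2 to the pairs $(a,b)$, $(a,c)$, $(c,b)$, and $(c,a)$, starting from the partition into classes. The number of parts is $\rho^{-O(1)}$, with an exponent that does not depend on $\eta$.

Draw a window $X=(x_i)$ of $a$ from the law of $a$ given $(b,U(a))$. Independently, draw a window $Y=(y_i)$ of $c$ from the law of $c$ given $(b,U(c))$. We claim that each of the following events has probability at least $0.9$.

- **(E1)** The window $X$ has points $a_-$ before $a$ and $a_+$ after $a$ that lie on the same side of the plane of $T$. The window $Y$ has points $c_-$ and $c_+$ with the analogous property.
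- **(E2)** Both windows exist, and $[x_i\,x_j\,y_k\,y_l]$ has the same sign for all $i<j$ and $k<l$.

For (E1), note that the samples for $X$ are corners of twins of $T$ at $b$, with respect to the coloring by $U(a)$. The same holds for $Y$ and $U(c)$. By Observation 3.1, with probability at least $0.99$ any two of the $N$ triangles behind either list are interlocked. Then (2) defines a 2-coloring of the unordered pairs in each window.

Call a position $j$ *bad* if there are no $i<j<k$ such that $\{i,j\}$ and $\{j,k\}$ have the same color. At a bad inner position, all pairs to the left have one color and all pairs to the right have the other. If $i<j<k$ were bad inner positions, then $\{i,j\}$, $\{i,k\}$, and $\{j,k\}$ would have the same color, which is impossible at $j$. So each window has at most four bad positions. By exchangeability, (E1) fails with probability at most $0.01+2(\delta+4/m)<0.1$.

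For (E2), suppose first that the $2N$ points in the two lists are independent and uniform in $U(a)$ and $U(c)$. By (W2), each window is then monotone for all pairs from the other, except with probability at most $2m^2\delta+O(N^2\theta)$. This implies (E2).

We pass from the actual distribution to this one in $2N$ steps. First replace the samples by uniform points, one at a time, conditioning on $T$. Then replace $a$, conditioning on $c$ and $U(a)$. Finally replace $c$, conditioning on the original $a$ and on $U(c)$. By Lemma 2.2, each step changes the probability of (E2) by at most $2\theta$. This proves the claim.

Hence (E1) and (E2) can occur together. Consider the plane obtained modulo $a$ and $c$. By (E2), there is a sign $\chi$ such that
$$\operatorname{sgn}[a\,a_\sigma\,c\,c_\tau]=\sigma\tau\chi\qquad\text{for }\sigma,\tau\in\{+,-\}.$$
So the line spanned by $c_\tau$ separates $a_-$ from $a_+$. This means that $c_\tau$ or $-c_\tau$ lies in the open cone spanned by $a_-$ and $a_+$. By (E1), this cone lies on one side of the line spanned by $b$, and $c_-$ and $c_+$ lie on a common side of that line. Hence the cone contains both $c_-$ and $c_+$ or both of their negatives. Then $[a\,a_+\,c\,c_-]$ and $[a\,a_+\,c\,c_+]$ have the same sign, a contradiction. ∎

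### 3.2 Finding Narrow Wedges

Suppose that every point $a\in A$ has been assigned a *partner* $a'\in A\setminus\{a\}$. A point $q\in P\setminus\{a,a'\}$ is a *witness* for a member of a family *at* its corner $a$ if all other corners lie strictly on one side of the plane $aa'q$. If almost all points are witnesses, then the member lies in a wedge around the line $aa'$ that contains few points of $P$. We use the same terms for the other classes.

**Lemma 3.3.** *Let $1/n\ll\eta\le\rho$, and consider a separated family of at least $\rho n^2$ tetrahedra. Then partners can be assigned in $A$ such that, for at least 90% of the tetrahedra, all but $\eta n$ points of $P$ are witnesses at the corner in $A$.*

*Proof.* Choose $\eta_2\ll\eta_1\ll\eta$. For $i=1,2$, take an $\eta_i$-fine partition with hulls $K_i(v)$. Color each tetrahedron by the cells of $b$, $c$, and $d$ in the first partition. This uses $M=\eta_1^{-O(1)}$ colors.

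*A random configuration.* Let $m=10^4$. Take a uniformly random tetrahedron $Q=(a,b,c,d)$ and $3m$ twins at $a$. Reserve $m$ twins for each of $b$, $c$, and $d$.

Let $p$ and $q$ be corners other than $a$, taken from two different ones of these $3m+1$ random tetrahedra. The triple $(a,p,q)$ determines both tetrahedra. Its entropy is therefore $2H(Q)-H(a,\text{color})$, and
$$H(a\mid p)\ge H(a\mid p,q)\ge2\log(\rho n^2)-\log(Mn)-2\log n=\log(\rho^2n/M).$$

Take $N$ from Lemma 2.3 for $m$ and a constant $\delta$ that is small in terms of $m$. Let $\theta$ be small in terms of $N$. Apply Lemma 2.2 to refine the second partition, with $v_j=a$ and with $Z_j$ ranging over all these $p$ and $(p,q)$.

For every point of $A$, independently of $Q$ and its twins, draw a window from the uniform distribution on its part. Let $a_-$ and $a_+$ be the predecessor and the successor of $a$ in its window. Note that $a_\pm\in K_2(a)$. We claim that, with probability at least $0.99$, the following holds.

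- **(T1)** The $3m+1$ tetrahedra are distinct, and $Q$ has at least $s=\rho n/(1000M)$ possible twins.
- **(T2)** The points $a_\pm$ exist, and $\operatorname{sgn}[a_-\,a\,p\,q]=\operatorname{sgn}[a\,a_+\,p\,q]$ for all $p,q$ as above.
- **(T3)** The segments $aa_\pm$ meet $Q$ only in $a$. For every corner $p\ne a$ of a twin, the segments $pa_\pm$ miss $Q$.
- **(T4)** For each $v\in\{b,c,d\}$, two of the twins reserved for $v$ have corners $v_-,v_+\in K_1(v)$ with $\operatorname{sgn}[a\,a_+\,v\,v_\pm]=\pm$.

By Observation 3.1, (T1) fails with probability at most $0.002$.

For (T2), condition on $(p,q,U(a))$ and replace $a$ by a uniform point of $U(a)$. By (W2), the window is missing or is not monotone for $p,q$ with probability at most $\delta+O(N^2\theta)$. We sum this over the $O(m^2)$ pairs. Moreover, $a$ is an end of its window with probability at most $2/m+O(\theta)$.

For (T3), note that each segment $aa_\pm$ enters at most one tetrahedron with corner $a$. This affects at most $2n$ tetrahedra. Now fix $Q$ and a corner $p$ of a twin other than $Q$, with $p\ne a$. The points $x$ for which the segment $px$ meets $Q$ form a polyhedron $S$ with $O(1)$ facets. The law of $a$ given $(p,U(a))$ is supported on points $x$ for which $px$ is an edge of a tetrahedron in the family. By almost disjointness, this law gives mass zero to $S\setminus\{a\}$. So, outside an event of probability $\theta$, this set contains at most a $\theta$ fraction of $U(a)$. It then contains one of the $N-1$ samples with probability at most $N\theta$.

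For (T4), condition on $a$ and $a_+$. The signs of $[a\,a_+\,x\,y]$ define a tournament on $v$ and the $m$ corresponding corners of its twins. This tournament has at most one source and one sink. By exchangeability, (T4) adds at most $6/(m+1)$ to the failure probability. This proves the claim.

*Close pairs and poles.* Assume (T1)–(T4), and let $u,v\in\{b,c,d\}$ be distinct. By (T2) and (T4), $[a\,a_\sigma\,v\,v_\tau]$ has sign $\sigma\tau$. So, modulo $a$ and $v$, the vectors $a_+,v_+,a_-,v_-$ wind around the origin in this order, and the four cones between consecutive ones cover the plane. Hence, for some $\sigma$ and $\tau$,
$$u=\lambda a_\sigma+\mu v_\tau+\kappa a+\nu v\qquad\text{with }\lambda,\mu>0\text{ and }\kappa,\nu\ne0. \tag{3}$$

If $\nu>0$, we call $\{u,v\}$ a *close pair*. In this case, let $q$ be a point such that the plane $aa_+q$ misses $K_1(v)$. We claim that $u$ and $v$ lie on the same side of this plane.

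Modulo $a$ and $a_+$, the points $v_-,v,v_+$ lie in an open half-plane, in this angular order. So $[a\,a_+\,x\,y]>0$ for $(x,y)=(v_-,v)$, $(v,v_+)$, and $(v_-,v_+)$. By (T2), the same holds for $[a_-\,a\,x\,y]$. Thus, modulo $a$ and $a_\sigma$, the point $v$ is a positive combination of $v_-$ and $v_+$. By (3), so is $u$. Applying (T2) to the pairs $(v_-,u)$ and $(u,v_+)$ shows that $u$ is such a combination modulo $a$ and $a_+$ as well. This proves the claim.

If $\nu<0$, then $\kappa>0$. Otherwise (3) would say that the segment $a_\sigma v_\tau$ meets the triangle $auv$, contrary to (T3). So the edge $uv$ passes through the interior of the triangle $\Delta=aa_\sigma v_\tau$. Call a point $p$ a *pole* of the edge $uv$ if the open segment $uv$ meets an open segment from $p$ to a point of $K_2(a)$. Then $v_\tau$ is a pole of $uv$.

In fact, $v_\tau$ is a pole of two edges of the triangle $bcd$. The plane of $\Delta$ meets $bcd$ in a segment that joins two of its edges, and one end of this segment is interior to $\Delta$. The segment misses the sides $aa_\sigma$ and $a_\sigma v_\tau$ by (T3). It misses the side $av_\tau$ because this is an edge of another tetrahedron. So its other end is interior to $\Delta$, too.

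*The close pairs usually connect $b$, $c$, and $d$.* Suppose that, with probability more than $0.01$, (T1)–(T4) hold and one of $b,c,d$ is in no close pair. By symmetry, we may assume that this happens for $d$ with constant probability. Then a twin reserved for $b$ provides a pole $p_1\in B$ of $bd$, and a twin reserved for $c$ provides a pole $p_2\in C$ of $cd$.

We fix the indices of these two twins, at the cost of a constant factor. By (T1), each triple $(Q,p_1,p_2)$ then has probability at most $1/(\rho n^2s^2)$. Hence there is a single pair $(p_1,p_2)$ that occurs with $\Omega(\rho s^2)$ tetrahedra $Q$. Write this number as $\rho'n^2$. We have $\rho'=\Omega(\rho^3/M^2)$, and so $\eta_2\ll\rho'$.

Discard those $Q$ for which one of the planes $p_1p_2b$, $p_1p_2c$, $p_1p_2d$ meets $K_2(a)$. By (F1), there are at most $3\eta_2n^2$ of them. Consider a remaining $Q$. If $p_i$ is a pole of $uv$, then $[p_1\,p_2\,u\,x]$ and $[p_1\,p_2\,v\,x]$ have opposite signs for some $x\in K_2(a)$, and hence also for $x=a$. So the plane $p_1p_2a$ separates $d$ from both $b$ and $c$, and neither $p_i$ is a pole of $bc$. Since each $p_i$ is a pole of two edges, both $p_1$ and $p_2$ are poles of both $bd$ and $cd$.

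Keep $t\ge\rho'n/4$ remaining tetrahedra that share the corner $d$ and have $K_2(a)$ on the same side of the plane $p_1p_2d$. Modulo $d$, choose coordinates in which $p_1=(-1,0,0)$, $p_2=(0,-1,0)$, and the third coordinate is positive on that side. Scaling the third coordinate to $1$ projects that side to a plane. In this plane, each of $b$ and $c$ lies directly to the left of a point of $K_2(a)$ and directly below another one. In particular, $b$ and $c$ lie in the axis-parallel bounding box $R(Q)$ of the image of $K_2(a)$.

Every horizontal or vertical line comes from a plane in $\mathbb R^3$. By (F1), it meets at most $\eta_2n$ of the boxes. If two boxes overlap in their horizontal or vertical ranges, then a line through a side of one meets the other. This happens for at most $4\eta_2nt<\binom t2$ pairs. So there are tetrahedra $Q$ and $\bar Q=(\bar a,\bar b,\bar c,d)$ such that $R(\bar Q)$ lies strictly below $R(Q)$ and either strictly to its left or strictly to its right.

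- If $R(\bar Q)$ lies to the left, then $b$ lies in the triangle formed by $\bar a$ and the two points of $K_2(a)$ to the right of $b$ and above $b$. So the line $db$ meets $\operatorname{conv}A$.
- If $R(\bar Q)$ lies to the right, then $\bar b+\lambda p_1=c+\mu p_2$ in our coordinates, for some $\lambda,\mu>0$. So a line through $d$ meets $\operatorname{conv}B$ and $\operatorname{conv}C$.

Both cases contradict the assumption that the family is separated.

*Choosing the partners.* We have shown that, with probability at least $0.98$, (T1)–(T4) hold and the close pairs connect $b$, $c$, and $d$. Fix the windows such that this remains true. Set $a'=a_+$, choosing $a'$ arbitrarily if $a_+$ does not exist.

For at least 98% of the tetrahedra, a point $q\notin\{a,a'\}$ is now a witness at $a$ whenever the plane $aa'q$ misses $K_1(b)$, $K_1(c)$, and $K_1(d)$. By (F1), at most $3\eta_1n^3+2n^2$ pairs $(Q,q)$ violate these conditions. Since $\eta_1\ll\eta\le\rho$, fewer than 1% of the tetrahedra are in more than $\eta n$ such pairs. ∎

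### 3.3 Three Narrow Wedges

Next we show that the triangles of a large family cannot lie in narrow wedges at all three corners.

**Lemma 3.4.** *Let $1/n\ll\eta\ll\rho$. Consider a family of at least $\rho n^2$ triangles, with arbitrary partners in all three classes. Then, for some triangle, more than $\eta n$ points of $P$ fail to be a witness at one of its corners.*

*Proof.* Suppose not. In this proof, a *witness* for $T=(a,b,c)$ is a witness at all three corners. For a witness $q$ and a corner $v$, let $\sigma_v(T,q)$ be the common sign of $[v\,v'\,q\,u]$ for the two other corners $u$. Let $\pi(T,q)=\operatorname{sgn}[a\,b\,c\,q]$. When we compare triangles, the subscripts $a,b,c$ refer to the classes.

*Stable points.* Consider a $\zeta$-fine partition with $\zeta\ge\eta$. A witness $q$ is *stable* for $T$ if the following holds.

- **(S1)** For each corner $v$, the plane $vv'q$ misses $K(u)$ for both other corners $u$.
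- **(S2)** The sign of $[a\,b\,c\,q]$ does not change if any one corner $v$ is replaced by a point of $K(v)$.

We claim that all but $O(\zeta n^3)$ pairs $(T,q)$ are stable. For (S1), this follows from (F1).

By symmetry, it suffices to check (S2) for $v=c$. At most $\zeta n^3$ pairs $(T,q)$ are such that $(q,c)$ violates (F2). For every other $(q,c)$, apply (F2) to $\pm[c\,c'\,q\,\cdot\,]$, and discard the at most $2\zeta n$ triangles at $c$ that contain an exceptional point. For each remaining pair in which $q$ is a witness, we get an affine function $g$ with $g(q)=0$, $g(a)>0$, $g(b)>0$, and $g<0$ on $K(c)$.

If (S1) holds but (S2) fails, then some $x\in K(c)$ has the form $x=\lambda a+\mu b+\nu q$. Since $[a\,a'\,q\,x]=\mu[a\,a'\,q\,b]$, (S1) gives $\mu>0$. Similarly $\lambda>0$. Thus $g(x)>0$, a contradiction. This proves the claim.

Choose $\zeta_2\ll\zeta_1\ll\rho$; we may assume that $\eta\ll\zeta_2$. Take a $\zeta_1$-fine and a $\zeta_2$-fine partition. Accordingly, we speak of *1-stable* and *2-stable* points.

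*Comparing the signs.* In this step we use the second partition. Consider the triangles for which the plane $aa'b$ misses $K(c)$. Group them by $a$, by the cell of $c$, and by the sign of $[a\,a'\,c\,b]$. If $T$ and $\bar T=(a,\bar b,\bar c)$ are in one group and $\bar c$ is a witness for $T$, then
$$\operatorname{sgn}[a\,a'\,\bar c\,c]=\operatorname{sgn}[a\,a'\,\bar c\,b]=\operatorname{sgn}[a\,a'\,c\,b].$$
By antisymmetry, $c$ cannot also be a witness for $\bar T$. So a group of size $t$ satisfies $\binom t2\le t\eta n$. There are $\zeta_2^{-O(1)}n$ groups, and hence they contain at most $\zeta_2n^2$ triangles in total.

For every other triangle, $K(c)$ contains a point $x=\lambda a'+\mu a+\nu b$. We have $[a\,b\,x\,q]=\lambda[a\,a'\,q\,b]$. By (S2), $\pi(T,q)=\operatorname{sgn}(\lambda)\,\sigma_a(T,q)$ for every 2-stable $q$. The same argument applies to the other corners. So all but $3\zeta_2n^2$ triangles $T$ have signs $e_a(T),e_b(T),e_c(T)$ such that
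$$\sigma_v(T,q)=e_v(T)\,\pi(T,q)\qquad\text{for all corners $v$ and all 2-stable $q$.} \tag{4}$$

*Two similar triangles.* Partition $C$ by applying (PT) with parameter $\zeta_1$ to the vectors $c\wedge c'\in\mathbb R^6$. Call $T$ *good* if

- it satisfies (4),
- at least $3n/4$ points are 1-stable for $T$,
- all but $\sqrt{\zeta_2}\,n$ points are 2-stable for $T$, and
- $[b\,x\,b'\,x']$ has the same sign for all $x$ in the part of $c$ in this partition of $C$.

All but $O(\zeta_1n^2)$ triangles are good.

Color each good triangle by the cells of its corners in the first partition, by the part of $c$, by the signs $e_v(T)$, and by the signs of
$$[a\,b\,a'\,b'],\qquad[b\,c\,b'\,c'],\qquad[c\,a\,c'\,a']. \tag{5}$$
At least $\zeta_1^{O(1)}n$ good triangles share a color and a corner $a$. Since $\zeta_2\ll\zeta_1$, two of them, $T=(a,b,c)$ and $\bar T=(a,\bar b,\bar c)$, are such that $\bar b,\bar c$ are 2-stable for $T$ and $b,c$ are 2-stable for $\bar T$. Fix a point $q$ that is 1-stable and 2-stable for both.

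*Exchanging corners.* Consider the triples $W=(a,b,\bar c)$ and $\bar W=(a,\bar b,c)$. By (S2), the sign $\pi(\cdot,q)$ is the same for $T$, $\bar T$, $W$, and $\bar W$. By (4) and (S1), $q$ is a witness for all four triples, and each $\sigma_v(\cdot,q)$ is the same for all four. The signs in (5) agree as well, by goodness and the choice of colors.

For a triple $(a,b,c)$, let
$$\alpha=[a\,b\,c\,a'],\qquad\beta=[a\,b\,c\,b'],\qquad\gamma=[a\,b\,c\,c'].$$
Permuting the columns shows that their signs are as follows.

| | $\operatorname{sgn}\alpha$ | $\operatorname{sgn}\beta$ | $\operatorname{sgn}\gamma$ |
|---|---|---|---|
| $W$ | $-\sigma_a(T,\bar c)$ | $\sigma_b(T,\bar c)$ | $-\sigma_c(\bar T,b)$ |
| $\bar W$ | $-\sigma_a(\bar T,c)$ | $\sigma_b(\bar T,c)$ | $-\sigma_c(T,\bar b)$ |

We have $\sigma_a(T,\bar c)=\operatorname{sgn}[a\,a'\,\bar c\,c]=-\sigma_a(\bar T,c)$. By (4), it follows that $\sigma_v(T,\bar c)=-\sigma_v(\bar T,c)$ for every $v$. In the same way, $\sigma_v(T,\bar b)=-\sigma_v(\bar T,b)$. Hence each of $\alpha,\beta,\gamma$ has opposite signs at $W$ and $\bar W$.

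On the other hand, the three-term Grassmann–Plücker relation gives
$$[a\,b\,c\,q]\,[a\,b\,a'\,b']=\alpha\,[b\,b'\,q\,a]+\beta\,[a\,a'\,q\,b], \tag{6}$$
together with its two cyclic shifts. At $W$, two of the numbers $\alpha\sigma_a(W,q)$, $\beta\sigma_b(W,q)$, $\gamma\sigma_c(W,q)$ have the same sign. In the corresponding version of (6), the two terms on the right then have the same sign. Both of them change sign when we pass to $\bar W$, but the left-hand side does not. This is a contradiction. ∎

### 3.4 The Upper Bound

**Theorem 3.5.** *There are absolute constants $\varepsilon\in(0,1)$ and $C_0$ such that, for all $n\ge k\ge4$, any $n$ points in $\mathbb R^3$ span at most $C_0(n/k)^{2-\varepsilon}$ pairwise almost disjoint convex polygons or polytopes with at least $k$ corners each.*

*Proof.* First let $k=4$. Replace each polytope by the convex hull of four of its corners. These hulls are still almost disjoint. Any two of them are either disjoint, or they share a corner and some plane through this corner strictly separates their remaining corners. Both conditions survive small perturbations. So we may assume that the coordinates are algebraically independent, and then all hulls are tetrahedra. A random partition of the points into four classes turns a constant fraction of them into a family. Let $\rho n^2$ be its size, and suppose that $1/n\ll\rho$.

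Lemma 3.2 gives a separated family of $\rho_1n^2$ tetrahedra with $\rho_1\ge\rho^{O(1)}$. Choose $\eta\ll\rho_1$ and apply Lemma 3.3 to each of the classes $A$, $B$, and $C$. For at least 70% of the tetrahedra, all but $3\eta n$ points are witnesses at $a$, $b$, and $c$ simultaneously. The faces $abc$ of these tetrahedra contradict Lemma 3.4. Hence $\rho<n^{-\varepsilon}$ for an absolute constant $\varepsilon>0$.

This also settles the case $k\le8$. For $k>8$, keep each point independently with probability $8/k$. By Chebyshev's inequality, each polytope keeps at least four corners with probability at least $1/2$. If $X$ points are kept, then the case $k=4$ shows that only $O(X^{2-\varepsilon})$ polytopes do so. The theorem follows from $\mathbb E X^{2-\varepsilon}\le(\mathbb EX^2)^{1-\varepsilon/2}=O((n/k)^{2-\varepsilon})$. ∎

## 4 Hypergraphs

### 4.1 Steiner Systems and Linear Spaces

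A *linear space* is a hypergraph with at least two edges, each of size at least two, in which every pair of vertices lies in exactly one edge. Examples are the Steiner systems $S(2,k,n)$ with $k<n$, and in particular all finite projective and affine planes. The following statement resembles the Sylvester–Gallai theorem, with convex polytopes in place of lines.

**Theorem 4.1.** *Only finitely many linear spaces whose edges all have size at least four admit a convex drawing in 3D. In particular, only finitely many Steiner systems $S(2,k,n)$ with $4\le k<n$ admit one.*

*Proof.* Consider a convex drawing of such a linear space on $n$ vertices. Let $e$ be an edge and $v$ a vertex outside $e$. The $|e|$ edges that join $v$ to the vertices of $e$ meet only in $v$, so $|e|\le n/3$.

By Theorem 3.5, the edges of size in $[k,2k)$ cover $O(k^\varepsilon n^{2-\varepsilon})$ pairs of vertices. Summing over $k=4,8,16,\dots$, the edges of size less than $\delta n$ cover $O(\delta^\varepsilon n^2)$ pairs. Fix $\delta>0$ such that this is at most $n^2/6$.

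Again by Theorem 3.5, there are only $O(1)$ larger edges. Any two of them share at most one vertex, so their sizes sum to at most $n+O(1)$. Since each has size at most $n/3$, they cover at most $n^2/6+O(n)$ pairs. Thus $\binom n2\le n^2/3+O(n)$, which bounds $n$. ∎

### 4.2 Surfaces and Meshes

Theorem 3.5 also applies when each polytope shares more than a corner with only a bounded number of others. A *polyhedral surface* is a closed connected surface in 3D that consists of convex polygons, any two of which are disjoint or meet in a common corner or side.

**Corollary 4.2.** *In a polyhedral surface with $n$ vertices, the faces that are not triangles have $O(n^{2-\varepsilon})$ sides in total. If there are no triangular faces, then the genus is $O(n^{2-\varepsilon})$.*

*Proof.* From each face with $k\ge4$ sides, cut out $\lfloor(k-2)/2\rfloor\ge k/5$ quadrilaterals along non-crossing diagonals. Each quadrilateral shares a side with at most four others and is almost disjoint from the rest. So a fifth of them are pairwise almost disjoint, and Theorem 3.5 applies. The bound on the genus follows from Euler's formula. ∎

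In contrast, abstract surfaces with $n$ vertices can have $\Omega(n^2)$ quadrilateral faces [1, 11].

A *hexahedral mesh* is a set of convex polytopes in 3D, each combinatorially equivalent to a cube, any two of which are disjoint or meet in a common vertex, edge, or facet.

**Corollary 4.3.** *A hexahedral mesh with $n$ vertices has $O(n^{2-\varepsilon})$ cubes.*

*Proof.* In each cube, take the convex hull of four pairwise non-adjacent corners. This hull meets an edge of the cube in just one point, which is a corner. So two such hulls are almost disjoint unless their cubes share a facet. Hence a seventh of them are pairwise almost disjoint, and Theorem 3.5 applies. ∎

Via Schlegel diagrams, this covers the boundaries of cubical 4-polytopes. So it answers the question of Avvakumov and Hubard [1] for three-dimensional complexes with a convex realization in either sense.

## 5 Conclusion and Open Problems

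We end with three questions that our method leaves open.

**The Exponent.** Our $\varepsilon$ depends on a hypergraph Ramsey number and is very small.

**Open Problem 5.1.** What is the correct exponent for the number of almost disjoint tetrahedra on $n$ points? Is it the same for planar convex quadrilaterals?

**Non-Convex Polygons.** Lemma 3.3 uses the whole convex hull of four corners, whereas a non-convex polygon may provide only two triangles with a common side.

**Open Problem 5.2.** Does a subquadratic bound hold for almost disjoint simple quadrilaterals that need not be convex?

**Small Designs.** Theorem 4.1 says nothing about triple systems, and it does not decide small cases such as the projective plane of order three, which is discussed in [6].

**Open Problem 5.3.** Does any Steiner system $S(2,k,n)$ with $4\le k<n$ have a convex drawing in 3D?
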